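# The algebraic regularity lemma with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tao proved that a definable graph over a field with $q$ elements has a bounded partition in which every pair is $O(q^{-1/4})$-regular. He asked whether $1/4$ can be replaced by $1/2$. We prove that it can, in every characteristic, and that $1/2$ is optimal. The main tool is a self-improvement theorem: any saving in the operator norm of an algebraic matrix over the extensions of a finite field forces a saving of $q^{1/2}$, with a uniform constant. We also lower the threshold in Tao's theorem on expanding polynomials from $|A||B|\ge Cq^{15/8}$ to $|A||B|\ge q^{3/2}$, and prove a Weil bound for representations of $\mathrm{SL}_r(\mathbb F_q)$.

## 1. Introduction

Throughout, $k$ is a field with $q$ elements and characteristic $p$, and $k_n$ is its extension of degree $n$. Norms of functions are $\ell^2$ norms for counting measure, and norms of matrices are operator norms.

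A subset of $k^a$ is *definable of complexity at most $M$* if $a\le M$ and the set is defined by a formula of length at most $M$ in the language of rings, with parameters in $k$.

### The problem

Let $E\subset V\times W$ be definable sets of bounded complexity, with $p$ large. Tao's algebraic regularity lemma [T1, Lemma 5] gives partitions of $V$ and $W$ into boundedly many definable cells such that
$$\big||E\cap(A\times B)|-\eta_{ij}|A||B|\big|\ll q^{-1/4}|V_i||W_j|\qquad(A\subset V_i,\ B\subset W_j),\tag{1}$$
where $\eta_{ij}$ is the density of $E$ in $V_i\times W_j$. For the Paley graph the exponent is $1/2$, and Tao raised the question whether this holds in all cases [T1, Example 7].

Pillay and Starchenko [PS], and independently Hrushovski, removed the restriction on $p$. Tao gave a spectral proof [T2], and Chevalier and Levi [CL] treated hypergraphs. To my knowledge the exponent $1/4$ has not been improved. We answer the question, in a stronger $\ell^2$ form.

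**Theorem 1.** *For every $M$ there is a constant $C$ with the following property. Let $k$ be any finite field, and let $V,W\neq\emptyset$ and $E\subset V\times W$ be definable of complexity at most $M$. Then there are partitions $V=\bigsqcup V_i$ and $W=\bigsqcup W_j$ into definable sets of complexity at most $C$, with $|V_i|\ge|V|/C$ and $|W_j|\ge |W|/C$, such that*
$$\big||E\cap(A\times B)|-\eta_{ij}|A||B|\big|\le Cq^{-1/2}\big(|A||B||V_i||W_j|\big)^{1/2}$$
*for all $i,j$ and all $A\subset V_i$, $B\subset W_j$. In particular, (1) holds with exponent $1/2$. It is false with any larger exponent.*

### Two further applications

Call $P\in k[x,y]$ *special* if $P=Q(F(x)+G(y))$ or $P=Q(F(x)G(y))$ for polynomials $Q,F,G$ over $k$. Tao [T1, Theorem 1] proved that in large characteristic a non-special $P$ satisfies $|P(A,B)|\gg q$ whenever $|A||B|\ge Cq^{15/8}$. Better thresholds are known for particular families; see, for example, [HLS].

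**Theorem 2.** *Let $P\in k[x,y]$ be non-special of degree at most $D$, and let $p$ be large in terms of $D$. For all $A,B\subset k$, the number of solutions of $P(a,b)=P(a',b')$ with $a,a'\in A$ and $b,b'\in B$ is*
$$\ll_D\ \frac{|A|^2|B|^2}{q}+q^{1/2}|A||B|+|A|^2+|B|^2.$$
*Consequently $|P(A,B)|\gg_D q$ whenever $|A||B|\ge q^{3/2}$.*

The counting bound is sharp over general finite fields. If $P$ is defined over a subfield with $\sqrt q$ elements and $A=B$ is that subfield, there are at least $q^{3/2}$ solutions. I do not claim that the threshold $q^{3/2}$ is optimal. Nor do I claim sharpness over prime fields, where Szemerédi–Trotter estimates are now available [MX].

**Theorem 3.** *Let $r\ge2$, and let $X\subset\mathrm{SL}_r$ be a geometrically irreducible subvariety defined over $k$ by at most $D$ equations of degree at most $D$. Suppose that $X(\bar k)X(\bar k)^{-1}$ generates a Zariski dense subgroup. Then every nontrivial irreducible unitary representation $\rho$ of $\mathrm{SL}_r(k)$ satisfies*
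$$\Big\|\sum_{x\in X(k)}\rho(x)\Big\|\ll_{r,D}q^{\dim X-1/2}.$$

For a curve $X$ this is square-root cancellation, uniformly in $\rho$.

### The method

The starting point is an idea of Kavrut and Wu [KW], who studied the progression $x,x+y,x+y^2$. They apply Cauchy–Schwarz repeatedly, choosing the variables so that each step replaces the kernel by a longer complete algebraic sum. They observe [KW, §3.1] that indefinite iteration could approach a limiting exponent, provided that every iterated kernel has square-root cancellation. Lewko [Le] met the same obstacle and avoided it by using a multiplicative symmetry of that problem. Other sharp operator bounds also rest on special structure, such as the Hecke operators in [PX].

We carry out such an iteration for an arbitrary algebraic kernel, without computing the iterated kernels. Two facts make this possible.

* The $\ell^2$ norm of a trace function grows like an integer power of $|k_n|^{1/2}$. At each step, any saving therefore rounds up to a saving of $|k_n|^{1/2}$.
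* Sawin's complexity bounds [Sa] are linear in each argument. So $m$ steps cost only $C^m$, which becomes a constant when we take $m$-th roots.

Reading off weights from estimates over extension fields is a classical device; see Hooley [Ho].

## 2. Self-improvement of operator norms

Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. A *mixed complex* on $\mathbb A^a_k$ is an object of $D^b_c(\mathbb A^a_k,\overline{\mathbb Q}_\ell)$ whose cohomology sheaves have finite filtrations with pointwise pure quotients of integer weights. Its *trace function* is the sequence $f=(f_n)_{n\ge1}$ of Frobenius traces $f_n:k_n^a\to\mathbb C$. Its *complexity* [Sa] is the largest sum of Betti numbers of its extension by zero to $\mathbb P^a$, restricted to a generic linear subspace of dimension $0,1,\dots,a$.

Call a sequence $f$ *admissible* if both $f$ and $\bar f$ are trace functions of mixed complexes. Let $c(f)$ be the least common bound for the complexities of two such complexes. We use the following facts.

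**(A1)** We have $c(f\pm g)\le c(f)+c(g)$. Conjugation, and multiplication of $f_n$ by $q^{\pm n}$, preserve $c(f)$.

**(A2)** We have $c(fg)\ll_a c(f)c(g)$. Pulling back by a polynomial map $\pi:\mathbb A^a\to\mathbb A^b$, or summing over its fibres, multiplies complexity by $O_{a,b,\deg\pi}(1)$.

**(A3)** The constant $1$ and the point masses $\delta_y$, for $y\in k^a$, have complexity $O_a(1)$. The function $\psi\circ\mathrm{Tr}_{k_n/k}$ on $\mathbb A^1$, for an additive character $\psi$, has complexity $O(1)$.

**(A4)** We have $\sum_x f_n(x)=\sum_i\pm\alpha_i^n$, with at most $c(f)$ terms. The signs and the numbers $\alpha_i$ do not depend on $n$.

Facts (A1) and (A3) follow from the definition, and (A4) is the Grothendieck trace formula. Fact (A2) is [Sa, Theorem 1.1], together with Deligne's theorem that $R\pi_!$ preserves mixedness [De, 3.3.1]. The constants do not depend on $k$ or $\ell$. In particular, the indicator $\delta_0\circ P$ of a hypersurface of bounded degree has bounded complexity.

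**Theorem 4.** *Let $K$ be admissible on $\mathbb A^a\times\mathbb A^b$, and regard $K_n$ as a $k_n^a\times k_n^b$ matrix. Let $w\in\mathbb Z$. If*
$$\|K_n\|=o\big(q^{n(w+1)/2}\big)\qquad(n\to\infty),$$
*then $\|K_1\|\ll_{a,b}c(K)\,q^{w/2}$.*

The hypothesis requires no rate of decay and no uniformity. We first prove a version for vectors.

**Lemma 5.** *Let $f$ be admissible and $w\in\mathbb Z$. If $\|f_n\|=o(q^{n(w+1)/2})$, then $\|f_n\|=O_f(q^{nw/2})$.*

*Proof.* Take a mixed complex with trace function $f$. Partition affine space into finitely many smooth connected locally closed $k$-subvarieties on which all the pure quotients of its cohomology sheaves are lisse. It suffices to treat the restriction of $f$ to one stratum $U$, of dimension $e$.

Pass to Jordan–Hölder factors and cancel isomorphic terms. This gives $f=\sum_i m_it_{\mathcal F_i}$ on $U$, where the $m_i$ are nonzero integers and the $t_{\mathcal F_i}$ are the trace functions of pairwise non-isomorphic irreducible lisse sheaves, each pure of integer weight. If the sum is empty, we are done. Otherwise let $v$ be the largest weight, and let $g$ be the sum of the terms of weight $v$. On $U(k_n)$ we have
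$$\|f_n\|^2=O(q^{n(v+e)}),\qquad\|f_n-g_n\|^2=O(q^{n(v+e-1)}).\tag{2}$$

If $\mathcal F_j$ has weight $v$, then $\overline{t_{\mathcal F_j}}=q^{nv}t_{\mathcal F_j^\vee}$ on $U(k_n)$. By [De, 3.3.1], the group $H^i_c$ of a sheaf of weight zero has weights at most $i$. The trace formula therefore gives
$$\frac{\|g_n\|^2}{q^{n(v+e)}}=\sum_{i,j}m_im_j\operatorname{tr}\Big(\mathrm{Fr}^n\,\Big|\,H_c^{2e}(U_{\bar k},\mathcal F_i\otimes\mathcal F_j^\vee)(e)\Big)+O(q^{-n/2}),\tag{3}$$
where $i,j$ run over the terms of weight $v$.

By Poincaré duality, the space in (3) is dual to $\mathrm{Hom}_{U_{\bar k}}(\mathcal F_i,\mathcal F_j)$. Its Frobenius eigenvalues have modulus $1$. The eigenvalue $1$ occurs exactly when $\mathrm{Hom}_U(\mathcal F_i,\mathcal F_j)\ne0$, that is, when $i=j$. Hence the average of (3) over $1\le n\le N$ tends to a limit that is at least $\sum m_i^2\ge1$.

With (2), this gives $\limsup q^{-n(v+e)}\|f_n\|^2\ge1$. The hypothesis now forces $v+e<w+1$. These are integers, so $v+e\le w$, and (2) completes the proof. ∎

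*Proof of Theorem 4.* Fix $y\in k^b$. Over all the fields $k_n$ simultaneously, define
$$f^{(0)}=\delta_y,\qquad f^{(1)}=Kf^{(0)},\qquad f^{(2)}=K^*f^{(1)},\qquad f^{(3)}=Kf^{(2)},\quad\dots$$
Each step consists of a pullback to $\mathbb A^{a+b}$, a multiplication by $K$ or $\bar K$, and a sum over the fibres of a projection. The ambient dimension never grows. By (A2), there is $C=C(a,b)$ with
$$c(f^{(m)})\le C\,(Cc(K))^m.\tag{4}$$

We claim that for each fixed $m$,
$$\|f_n^{(m)}\|=O(q^{nmw/2})\qquad(n\to\infty),\tag{5}$$
where the constant may depend on everything except $n$. This is clear for $m=0$. If it holds for $m$, then
$$\|f^{(m+1)}_n\|\le\|K_n\|\,\|f_n^{(m)}\|=o\big(q^{n((m+1)w+1)/2}\big),$$
and Lemma 5 gives it for $m+1$.

We now make the constant uniform. By (A2), (A4) and (4),
$$u_n:=\|f_n^{(m)}\|^2=\sum_{i=1}^{N}\pm\alpha_i^n,\qquad N\ll_{a,b}(Cc(K))^{2m}.$$
By (5), the rational function $\sum_{n\ge1} u_nz^n$ has no pole in $|z|<q^{-mw}$. So, after cancelling equal terms of opposite sign, every remaining $\alpha_i$ has $|\alpha_i|\le q^{mw}$. Thus $u_1\le Nq^{mw}$.

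Finally, $u_1=\langle(K_1^*K_1)^m\delta_y,\delta_y\rangle$. Summing over $y$ gives
$$\|K_1\|^{2m}\le\operatorname{tr}\big((K_1^*K_1)^m\big)\ll_{a,b}q^b\,(Cc(K))^{2m}q^{mw}.$$
Take $2m$-th roots and let $m\to\infty$. ∎

**Two examples.**

(a) Let $\psi$ be nontrivial, and let $f\in k[x,y]$ have degree less than $p$ and not be of the form $g(x)+h(y)$. Put $K_n=\psi(\mathrm{Tr}_{k_n/k}f)$. The polynomial $f(x,y)-f(x',y)-f(x,y')+f(x',y')$ is nonconstant, so Weil's bound gives $\operatorname{tr}((K_nK_n^*)^2)=O(q^{7n/2})$. Theorem 4 with $w=1$ yields
$$\Big|\sum_{x,y\in k}\alpha_x\beta_y\,\psi(f(x,y))\Big|\ll_{\deg f}q^{1/2}\|\alpha\|\|\beta\|.$$

(b) Zhi [Zh] studies the curves $t=aF(x)+bG(x)+\lambda ab$, where $F,G$ are nonconstant, $\lambda\ne0$ and $p>\deg F+\deg G$. He bounds the norm of their centred incidence matrix by $O(q^{5/8})$, and by $O(q^{1/2})$ in the quadratic case. Applied to his first bound, Theorem 4 gives $O(q^{1/2})$ in every degree.

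## 3. Proof of Theorem 1

In this section implied constants depend only on $M$, and "definable" means definable of complexity $O(1)$. We assume that $q$ is large in terms of $M$, since otherwise the trivial partitions work. We use two standard theorems.

**Counting [CDM].** For each formula $\phi(x;y)$ there is a finite set of pairs $(d,\mu)\in\mathbb Z_{\ge0}\times\mathbb Q_{>0}$ with the following property. In every finite field, every nonempty set $\{x:\phi(x;y)\}$ has $\mu q^d+O_\phi(q^{d-1/2})$ elements for one of these pairs. The set of $y$ giving a particular pair is defined by a formula independent of the field. We call $d$ the *dimension* of the set.

**Quantifier elimination [Ki].** In all sufficiently large finite fields, each formula is equivalent to a fixed Boolean combination of formulas $\exists t\,(P(x,t)=0)$, where $P$ is an integer polynomial and $t$ is a single variable.

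**Lemma 6.** *Take a formula of bounded length with parameters in $k$, and let $f_n$ be the indicator of the set it defines over $k_n$. Then $Nf$ is admissible of complexity $O(1)$ for some positive integer $N=O(1)$.*

*Proof.* By quantifier elimination, (A1) and (A2), it suffices to treat $\exists t\,(P(x,t)=0)$ with $P\in k[x,t]$ of degree at most $s=O(1)$. Let $z(x)$ indicate that $P(x,\cdot)$ is the zero polynomial, and put
$$\nu(x)=\#\{t\in k_n:P(x,t)=0\}-q^nz(x)\in\{0,\dots,s\}.$$
Both $z$ and $\nu$ are admissible of bounded complexity, and $f=z+1-\prod_{i=1}^s(1-\nu/i)$. ∎

The next lemma constructs the partition, following the spectral argument of [T2]. It also produces a polynomial that removes the large singular values. This polynomial does not depend on the field, which will let us apply Theorem 4.

**Lemma 7.** *Let $V,W$ be nonempty definable sets of dimensions $d,e$. Let $H:V\times W\to\{0,\dots,M\}$ have definable level sets. Put $T=q^{-(d+e)/2}H$ and $S=TT^*$.*

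*(i) There is a partition of $V$ into definable cells of size $\gg|V|$ such that $\|(1-\Pi)S\|\ll q^{-1/2}$. Here $\Pi$ is the orthogonal projection onto the functions constant on each cell.*

*(ii) There is $\Phi\in\mathbb Z[X]$ with $\Phi(0)\ne0$, depending only on $M$ and the complexity bound, such that $\|\Phi(S)T\|\ll q^{-1/4}$.*

*Proof.* We have $S(x,z)=q^{-d}g(x,z)$, where $g(x,z)=q^{-e}\sum_yH(x,y)H(z,y)$. The counting theorem gives
$$g(x,z)=\gamma(x,z)+O(q^{-1/2}).$$
Here $\gamma$ is symmetric, takes values in a fixed finite set of rationals, and has definable level sets.

For $x,x'\in V$, the set $\{z\in V:\gamma(x,z)\ne\gamma(x',z)\}$ has size either $O(q^{d-1})$ or $\gg q^d$. Write $x\sim x'$ in the first case. Since $q$ is large, this is a definable equivalence relation.

We show that it has $O(1)$ classes. The vector $v_x=q^{-d/2}g(x,\cdot)$ is the image under $T$ of $q^{-e/2}H(x,\cdot)$, which has norm $O(1)$. If $x\not\sim x'$, then $\|v_x-v_{x'}\|\ge\delta$ for some $\delta\gg1$. The Hilbert–Schmidt norm of $T$ is $O(1)$, so $T$ is within $\varepsilon$ of an operator of rank $O(\varepsilon^{-2})$. Hence all the $v_x$ lie within $\delta/4$ of a bounded ball in a subspace of bounded dimension. Only $O(1)$ of them can be $\delta$-separated.

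Each class is definable, so its size is $\gg q^d$ or $O(q^{d-1})$. Choose a point $x_i$ in each large class. Let $V_1,\dots,V_r$ be the large classes, with all the small classes added to $V_1$.

For all but $O(q^{2d-1})$ pairs $(x,z)\in V_i\times V_j$, we have
$$\gamma(x_i,z)=\gamma(x,z)=\gamma(x,x_j).$$
Fix an $x$ for which this fails for only $O(q^{d-1})$ values of $z$. Then $\gamma(x_i,\cdot)$ equals a constant $\gamma_{ij}$ on all but $O(q^{d-1})$ points of $V_j$. It follows that $\gamma=\gamma_{ij}$ on all but $O(q^{2d-1})$ points of $V_i\times V_j$, and that $\gamma_{ij}=\gamma_{ji}$.

Let $S_0$ be the matrix equal to $q^{-d}\gamma_{ij}$ on $V_i\times V_j$. Then $S-S_0$ has Hilbert–Schmidt norm $O(q^{-1/2})$. Since $(1-\Pi)S_0=0$, this proves (i).

For (ii), write $|V_i|=\mu_iq^d+O(q^{d-1/2})$ by the counting theorem. The operator $S_0$ vanishes on $\ker\Pi$. In the orthonormal basis $|V_i|^{-1/2}1_{V_i}$ of the range of $\Pi$, its matrix is
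$$\big(\gamma_{ij}\sqrt{\mu_i\mu_j}\big)_{i,j}+O(q^{-1/2}).$$
The symmetric matrices $(\gamma_{ij}\sqrt{\mu_i\mu_j})$ have algebraic entries and belong to a fixed finite set. Choose $\Phi\in\mathbb Z[X]$ vanishing at all their nonzero eigenvalues, with $\Phi(0)\ne0$. Every eigenvalue of $S$ is then within $O(q^{-1/2})$ of a root of $X\Phi(X)$. Therefore
$$\|\Phi(S)T\|^2=\|S\Phi(S)^2\|\ll q^{-1/2}.\qquad∎$$

*Proof of Theorem 1.* Let $d,e$ be the dimensions of $V,W$. Fix formulas for $V,W,E$, chosen so that the last implies $(x,y)\in V\times W$. Interpret them over each $k_n$.

Call $n$ *good* if $V(k_n)$ and $W(k_n)$ are nonempty and have dimensions $d$ and $e$. Thus $n=1$ is good. By the counting theorem, goodness is expressed by a sentence of bounded length with parameters in $k$. Let $H_n$ be the indicator of $E(k_n)$ on the ambient affine space if $n$ is good, and let $H_n=0$ otherwise. By Lemma 6, a bounded integer multiple of $H$ is admissible of bounded complexity.

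With $\Phi$ from Lemma 7, put
$$K_n=\Phi\big(q^{-n(d+e)}H_nH_n^*\big)H_n.$$
By (A1) and (A2), a bounded integer multiple of $K$ is also admissible of bounded complexity. Lemma 7(ii), applied over $k_n$, gives
$$\|K_n\|\ll q^{n((d+e)/2-1/4)}$$
for good $n$, and $K_n=0$ for all other $n$. Theorem 4 with $w=d+e-1$ gives $\|K_1\|\ll q^{(d+e-1)/2}$. In the notation of Lemma 7 for $H=1_E$, this says
$$\|\Phi(S)T\|\ll q^{-1/2}.\tag{6}$$

Write $\Phi(X)=\Phi(0)+X\Psi(X)$, and let $\Pi_V$ be the projection from Lemma 7(i). Then
$$\Phi(0)(1-\Pi_V)T=(1-\Pi_V)\Phi(S)T-(1-\Pi_V)S\,\Psi(S)T.$$
Since $\|T\|\ll1$, both terms on the right have norm $O(q^{-1/2})$, by (6) and Lemma 7(i). So $\|(1-\Pi_V)T\|\ll q^{-1/2}$.

Exchanging $V$ and $W$ gives a partition of $W$ with $\|T(1-\Pi_W)\|\ll q^{-1/2}$. Hence
$$\|1_E-\Pi_V1_E\Pi_W\|\ll q^{-1/2}(|V||W|)^{1/2}.$$
The matrix $\Pi_V1_E\Pi_W$ equals $\eta_{ij}$ on $V_i\times W_j$. Pairing with $1_A$ and $1_B$, and using $|V|\ll|V_i|$ and $|W|\ll|W_j|$, proves the inequality.

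For optimality, let $q$ be odd, $V=W=k$, and $E=\{(x,y):x-y\text{ is a square}\}$. Take any sets $V_i,W_j$ of size at least $q/C$. Gauss sums give $\eta_{ij}=1/2+O_C(q^{-1/2})$, so $|1_E-\eta_{ij}|\ge1/3$ everywhere when $q$ is large. By Khintchine's inequality there are signs $\varepsilon_y$ with
$$\sum_{x\in V_i}\Big|\sum_{y\in W_j}(1_E(x,y)-\eta_{ij})\varepsilon_y\Big|\gg_Cq^{3/2}.$$
Split $W_j$ according to $\varepsilon_y$, and $V_i$ according to the sign of the inner sum. One of the four resulting pairs $(A,B)$ has discrepancy $\gg_Cq^{3/2}\ge q^{-1/2}|V_i||W_j|$. ∎

## 4. Proof of Theorem 2

We first extend the upper bound in Vinh's point–line theorem [Vi] to two-parameter families of plane curves. Implied constants in this section depend only on $D$.

**Proposition 8.** *Let $R(x,y)$ and $h(x)$ be polynomials over $k$ of degree at most $D$, where $x,y\in\mathbb A^2$. Put $X=\{h\ne0\}$. Suppose that for each $x\in X(\bar k)$, the polynomial $R(x,\cdot)$ is nonzero and shares a nonconstant factor with $R(x',\cdot)$ for at most $D$ points $x'\in X(\bar k)$. Let $\mathcal L\subset X(k)$ and $\mathcal P\subset k^2$, with $R(\cdot,y)\not\equiv0$ for all $y\in\mathcal P$. Then*
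$$\#\{(x,y)\in\mathcal L\times\mathcal P:R(x,y)=0\}\ll\frac{|\mathcal L||\mathcal P|}{q}+(q|\mathcal L||\mathcal P|)^{1/2}.$$

*Proof.* We may assume that $q$ is large. Let $N$ be the $k^2\times k^2$ matrix indicating that $h(x)\ne0$ and $R(x,y)=0$. Obtain $H$ from $NN^*$ by replacing every entry greater than $D^2$ by zero. The level sets of $H$ are definable of bounded complexity.

By Bézout's theorem and the hypothesis, the symmetric matrix $NN^*-H$ has at most $D$ nonzero entries in each row, each at most $Dq$. Put $Z=q^{-2}NN^*$ and $Z_0=q^{-2}H$. Then
$$\|Z-Z_0\|\ll q^{-1},\qquad\|Z_0\|\ll1,\qquad\|N\|\ll q.$$
Lemma 7(ii), applied to $H$ with $V=W=k^2$, gives $\|\Phi(Z_0^2)Z_0\|\ll q^{-1/4}$. Therefore
$$\|\Phi(Z^2)N\|^2=q^2\|\Phi(Z^2)^2Z\|\ll q^{7/4}.$$

The same argument applies over every $k_n$, with the same $\Phi$. The kernel $\Phi(Z^2)N$ is admissible of bounded complexity. Theorem 4 with $w=1$ gives $\|\Phi(Z^2)N\|\ll q^{1/2}$, and hence $\|\Phi(Z_0^2)N\|\ll q^{1/2}$.

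Every entry of $\Phi(Z_0^2)-\Phi(0)I$ is $O(q^{-2})$. For $y\in\mathcal P$, column $y$ of $N$ has at most $Dq$ nonzero entries. So
$$\Phi(0)N(x,y)=\big(\Phi(Z_0^2)N\big)(x,y)+O(q^{-1})\qquad(y\in\mathcal P).$$
Summing over $\mathcal L\times\mathcal P$ finishes the proof. ∎

The next lemma is known (see [ER] and [T1]). We include a short proof.

**Lemma 9.** *If $P$ is non-special of degree at most $D$ and $p$ is large in terms of $D$, then the map*
$$\varphi:\mathbb A^4\to\mathbb A^4,\qquad\varphi(a_1,a_2,b_1,b_2)=\big(P(a_i,b_j)\big)_{i,j\in\{1,2\}}$$
*is dominant.*

*Proof.* We show that if the Jacobian determinant of $\varphi$ is the zero polynomial, then $P$ is special. The polynomials $Q,F,G$ can be taken of degree at most $D$, so this is a first-order statement. By compactness, it suffices to prove it over a field $L$ of characteristic zero. We may assume that $P$ depends on both variables.

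Put $\rho=P_x/P_y$. The vanishing of the Jacobian says
$$\rho(a_1,b_1)\rho(a_2,b_2)=\rho(a_1,b_2)\rho(a_2,b_1).$$
Specializing $(a_2,b_2)$ gives $\partial_1P=\partial_2P$, where $\partial_1=\alpha(x)\partial_x$ and $\partial_2=\beta(y)\partial_y$ for nonzero rational functions $\alpha,\beta$ over $L$.

Write $P=\sum f_i(x)g_i(y)$, with both families of polynomials linearly independent. The equation $\partial_1P=\partial_2P$ shows that $\partial_1$ preserves $U=\mathrm{span}(f_i)$ and $\partial_2$ preserves $U'=\mathrm{span}(g_i)$, and that their matrices are transposes of each other.

*Suppose these matrices are nilpotent.* Since $U$ contains a nonconstant polynomial, some $F\in U$ has $\partial_1F=1$. By induction, everything killed by a power of $\partial_1$ is a polynomial in $F$, so $U\subset L[F]$. Similarly $U'\subset L[G]$ with $\partial_2G=1$. Thus $P$ is a polynomial in $F$ and $G$ whose two partial derivatives agree. Hence $P=Q(F+G)$.

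*Suppose they are not nilpotent.* Take an eigenvector of $\partial_1$ over $\bar L$ with nonzero eigenvalue. Up to a scalar, it is a power of a monic polynomial $F$ whose root multiplicities have greatest common divisor $1$. Then $\partial_1F=\kappa F$ with $\kappa\ne0$, so $1/\alpha=F'/(\kappa F)$. The poles and residues of $1/\alpha$ determine $F$, so $F\in L[x]$.

If a nonzero polynomial $f$ satisfies $\partial_1f=\lambda f$, then $f'/f=(\lambda/\kappa)F'/F$. Comparing residues shows that $\lambda/\kappa$ is an integer $i\ge0$ and that $f$ is a scalar multiple of $F^i$. There are no nontrivial Jordan blocks: the equation $(\partial_1-i\kappa)f=F^i$ would give $(f/F^i)'=F'/(\kappa F)$, whereas a derivative has no residues.

So $U\subset L[F]$. Likewise $U'\subset L[G]$, with $\partial_2G=\kappa'G$ and $\kappa'\neq0$. In the expansion $P=\sum c_{ij}F^iG^j$, only terms with $i\kappa=j\kappa'$ can occur. These pairs $(i,j)$ are multiples of a single pair $(i_0,j_0)$, so $P=Q(F^{i_0}G^{j_0})$. ∎

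*Proof of Theorem 2.* We group the variables as $x=(a,a')$ and $y=(b,b')$, as in [RSS], and put $R(x,y)=P(a,b)-P(a',b')$. Let $\Omega\subset\bar k$ be the set of $a$ for which $P(a,\cdot)$ is constant. Define $\Omega'$ in the same way for the second variable. Both sets have at most $D$ elements.

Let $\Sigma$ be the set of pairs $\big((a_1,a_1'),(a_2,a_2')\big)$, with all coordinates in $\bar k\setminus\Omega$, for which the two curves
$$P(a_1,b)=P(a_1',b'),\qquad P(a_2,b)=P(a_2',b')$$
share a component. We claim that $\dim\Sigma\le2$.

By Lemma 9, $\varphi$ has finite fibres over a dense open set $O$. The set $Y$ of pairs $(a_1,a_2)$ for which $\varphi(a_1,a_2,\cdot,\cdot)$ misses $O$ has dimension at most $1$. Fix $(a_1,a_2)\notin Y$, and choose $b_1,b_2$ with $\varphi(a_1,a_2,b_1,b_2)\in O$.

Suppose that $(a_1',a_2')$ completes $(a_1,a_2)$ to a point of $\Sigma$, with shared component $\Gamma$. Since $P(a_1',\cdot)$ is nonconstant, the projection of $\Gamma$ to the $b$-line is finite, hence surjective. Choose $b_j'$ with $(b_j,b_j')\in\Gamma$. Then
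$$\varphi(a_1',a_2',b_1',b_2')=\varphi(a_1,a_2,b_1,b_2),$$
which leaves finitely many possibilities for $(a_1',a_2')$.

So the part of $\Sigma$ with $(a_1,a_2)\notin Y$ has dimension at most $2$. By symmetry, so does the part with $(a_1',a_2')\notin Y$. The rest lies in a copy of $Y\times Y$. This proves the claim.

It follows that the points $x$ with infinite fibre $\Sigma_x$ form a set of dimension at most $1$. By quantifier elimination in algebraically closed fields, $\Sigma$ is constructible of bounded complexity. So these points lie on a curve of bounded degree, and the finite fibres have bounded size. All these sets are Galois stable. Hence there is a nonzero $h\in k[a,a']$ of bounded degree that vanishes at these points, and also whenever $a\in\Omega$ or $a'\in\Omega$. The pair $(R,h)$ satisfies the hypothesis of Proposition 8, with $D$ replaced by $O(1)$.

Put $A_0=A\setminus\Omega$ and $B_0=B\setminus\Omega'$, and first count solutions in $A_0^2\times B_0^2$. There are $O(|A|)$ points $x\in A_0^2$ with $h(x)=0$, and each gives $O(|B|)$ solutions. By Proposition 8, the other points give
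$$O\big(|A|^2|B|^2/q+q^{1/2}|A||B|\big)$$
solutions.

The full count is $\|r\|^2$, where $r(t)=\#\{(a,b)\in A\times B:P(a,b)=t\}$. The $O(|A|+|B|)$ pairs outside $A_0\times B_0$ change $\|r\|$ by $O(|A|+|B|)$. This proves the counting bound.

If $|A||B|\ge q^{3/2}$, then $|A|,|B|\ge q^{1/2}$, so the first term of the bound dominates. Cauchy–Schwarz then gives $|P(A,B)|\ge|A|^2|B|^2/\|r\|^2\gg q$. ∎

## 5. Proof of Theorem 3

Write $G=\mathrm{SL}_r$. On $G\times G$, extended by zero to the ambient affine space, put
$$K_n(g,h)=|G(k_n)|\,1_X(gh^{-1})-|X(k_n)|.$$
By (A1)–(A3), this kernel is admissible of complexity $O_{r,D}(1)$. It annihilates the constant functions on $G(k_n)$. Decomposing the regular representation gives
$$\|K_n\|=|G(k_n)|\max_{\rho\ne1}\Big\|\sum_{x\in X(k_n)}\rho(x)\Big\|.$$

For large $n$, let $\mu_n$ be the uniform probability measure on $X(k_n)$. It suffices to show that $\max_{\rho\ne1}\|\rho(\mu_n)\|\to0$. Indeed, Theorem 4 then applies with $w=2(\dim G+\dim X)-1$, and we divide by $|G(k)|\gg_r q^{\dim G}$.

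By the theorem on subgroups generated by irreducible subvarieties [Bo, Proposition 2.2], there is an $m$ for which the map
$$X^{2m}\to G,\qquad(x_i)\mapsto x_1x_2^{-1}\cdots x_{2m-1}x_{2m}^{-1}$$
is dominant. Over a dense open set $G_0$, its fibres have dimension $2m\dim X-\dim G$. The preimage of $G\setminus G_0$ is a proper closed subset of the geometrically irreducible variety $X^{2m}$.

Let $\nu_n$ be the image of $\mu_n^{\otimes 2m}$ under this map. By the Lang–Weil estimates, $\nu_n=\nu_n'+\nu_n''$, where $\nu_n''$ has mass $o(1)$ and $0\le\nu_n'\le O(1/|G(k_n)|)$. Plancherel's theorem gives
$$\dim\rho\cdot\|\rho(\nu_n')\|^2\le|G(k_n)|\sum_g\nu_n'(g)^2=O(1).$$
A nontrivial $\rho$ is nontrivial on some root copy of $\mathrm{SL}_2(k_n)$, so $\dim\rho\ge(q^n-1)/2$. Hence $\|\rho(\mu_n)\|^{2m}=\|\rho(\nu_n)\|=o(1)$, uniformly in $\rho\neq 1$. ∎
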